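\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Thin obstacles for the $p$-Laplacian]{Sharp regularity in the thin obstacle problem for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal regularity in the thin obstacle problem for the $p$-Laplacian, in the plane for every $1<p<\infty$, and in any dimension for $p$ close to $2$. On each side of the obstacle, solutions are of class $C^{1,\tau}$ with
$$
\tau=\min\left\{\frac12,\ \frac{p+\sqrt{p^2+32(p-1)}}{16(p-1)}\right\},
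$$
and no larger exponent is possible.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the thin obstacle, or Signorini, problem for the $p$-Laplacian, $1<p<\infty$. Given an obstacle $\varphi$ on the flat disc $B_1'=B_1\cap\{x_n=0\}\subset\R^n$, one minimizes
$$
\int_{B_1}|\nabla v|^p\,dx
$$
among functions that are even in $x_n$, have prescribed boundary values, and satisfy $v\ge\varphi$ on $B_1'$. The minimizer $u$ solves
\begin{equation}\label{EL}
u\ge\varphi\ \text{ on }B_1',\qquad \Delta_pu\le0\ \text{ in }B_1,\qquad \Delta_pu=0\ \text{ in }B_1\setminus\Lambda,
\end{equation}
where $\Lambda:=\{x\in B_1':u=\varphi\}$ is the contact set. Its boundary $\Gamma$ in $B_1'$ is the free boundary. The normal derivative of $u$ jumps across $\Lambda$, so regularity is measured in closed half-balls.

Problems of this kind describe semipermeable membranes and unilateral contact. For $p=2$, solutions are $C^{1,\alpha}$ by Caffarelli \cite{C79}, and the optimal class $C^{1,1/2}$ was reached by Athanasopoulos and Caffarelli \cite{AC}; see also \cite{ACS,PSU}. Uniformly elliptic extensions can be found in \cite{CFR,DS,RS}. For $p\ne2$, Andersson and Mikayelyan \cite{AM} proved $C^{1,\alpha}$ regularity for the zero obstacle, with a small unspecified $\alpha$. Their theorem was extended to variable exponents in \cite{BLOP} and to Orlicz growth in \cite{BSS}. To our knowledge, the optimal exponent has not been determined for any $p\neq2$, even in the plane. The tools of the linear theory, Almgren's frequency and tangential semiconvexity, are not available.

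For thick obstacles the picture is more complete. Optimal estimates at the free boundary are due to Andersson, Lindgren and Shahgholian \cite{ALS} and, in the presence of a singular absorption, to Ara\'ujo, Teymurazyan and Voskanyan \cite{ATV}.

\medskip

Set
\begin{equation}\label{tau}
\tau_p:=\frac{p+\sqrt{p^2+32(p-1)}}{16(p-1)},\qquad \tau:=\min\left\{\frac12,\tau_p\right\}.
\end{equation}
The number $\tau_p$ decreases from $+\infty$ to $1/8$ as $p$ runs over $(1,\infty)$, and $\tau_2=1/2$. Let $\varphi\in C^{1,\beta}$ with $\beta>1/2$. We prove (Theorem \ref{main}) that
$$
\|u\|_{C^{1,\tau}(\overline{B_{1/2}^+})}\le C\left(\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^{1,\beta}(B_1')}\right)
$$
if $n=2$ and $1<p<\infty$, or if $n\ge3$ and $|p-2|\le\delta(n,\beta)$. In the same range, solutions with zero obstacle vanish on $\Gamma$ at the sharp rate $1+\tau_p$. For all $n$ and $p$ we show that $\tau$ cannot be improved, and that $u$ is pointwise $C^{1,1/2}$ at the free boundary points where $\nabla\varphi\ne0$.

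We do not obtain the uniform estimate for $n\ge3$ and $p$ away from $2$. At the free boundary, what is missing there is the classification of blow-ups in Proposition \ref{blowup}. A similar distinction between the plane and higher dimensions is familiar from the $C^{p'}$ conjecture \cite{ATU,LL}.

\medskip

The scheme of the proof is borrowed from \cite{ATV}; a related splitting appears in \cite{ALS}. At each scale we compare the gradient of the obstacle with the slope of $u-\varphi$. When the gradient is small, $u$ is close to a solution with zero obstacle, and the relevant exponent is $\tau_p$. When it is large, we subtract the linear part of the energy and rescale. This leads to a linear Signorini problem, with exponent $1/2$.

In contrast with the thick case, both exponents are attained by homogeneous solutions of the limit problems, so a Liouville argument would lose the endpoint. We show instead that in both regimes the errors are summable over the scales, and we absorb them with one improvement of flatness lemma.

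Some other ideas are taken from the literature. The hodograph computations go back to Aronsson \cite{A} and to Iwaniec and Manfredi \cite{IM}. The linearization at a profile is in the spirit of De Silva \cite{DeS}. The passage by compactness from a qualitative expansion to an improvement within a bounded range of scales follows Sobral, Teixeira and Urbano \cite{STU}.

\medskip

Section \ref{s2} gives a first decay estimate at free boundary points. In Section \ref{s3} we construct the model profile and classify blow-ups, and in Section \ref{s4} we prove the improvement of flatness. Small gradients are treated in Section \ref{s5}, the adjusted scaling in Section \ref{s6}, and large gradients in Section \ref{s7}, which ends with the main theorem. Two auxiliary lemmas are proved in Appendix \ref{AppA}. The known facts (B1)--(B6) are listed in Appendix \ref{AppB}.

\subsection*{Notations and assumptions}
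We write $x=(x',x_n)$ and $B_r^+=B_r\cap\{x_n>0\}$, and we view functions of $x'$ as functions of $x$. A \emph{solution} is a continuous function in $W^{1,p}_{\rm loc}$, even in $x_n$, that satisfies \eqref{EL} in the domain considered. The exponent $\beta\in(1/2,1]$ is fixed, and $[\nabla\varphi]_\beta$ is the H\"older seminorm. We set
$$
\lambda:=1+\tau_p,\qquad A(\xi):=I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2}.
$$
Constants depend on $n,p,\beta$, locally uniformly in $p$. We also fix a base exponent
\begin{equation}\label{p0}
p_0\in(1,\infty)\ \text{ if }n=2,\qquad p_0=2\ \text{ if }n\ge3.
\end{equation}
We call $p$ \emph{admissible} if $|p-p_0|\le\delta$, where $\delta=\delta(n,p_0,\beta)>0$ will be decreased finitely many times. In the plane one simply takes $p_0=p$.

\section{Decay at free boundary points}\label{s2}

In this section $n$ and $p$ are arbitrary. It is essential that the constants do not depend on the slope of the obstacle.

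\begin{lemma}\label{lip}
Let $u$ be a solution in $B_1$ with affine obstacle $\ell$, and let $s<1$. Then $|\nabla(u-\ell)|\le C(s)\sup_{B_1}|u-\ell|$ in $B_s$.
\end{lemma}

\begin{proof}
Put $w=u-\ell$ and assume $\sup|w|=1$. Consider first any $p$-harmonic $u$ and any affine $\ell$. If $|\nabla\ell|\le N$, the estimate is contained in (B4). If $|\nabla\ell|>N$, then $(u-\ell(0))/|\nabla\ell|$ is locally bounded in $C^{1,\alpha}$ and lies within $1/N$ of a linear function of slope one. For large $N$ its gradient therefore stays away from zero, and Schauder estimates apply to $\tr(A(\nabla u)D^2w)=0$.

In general, $w\ge0$ on $B_1'$, so (B1) and a barrier give $w\ge-C|x_n|$ locally. Let $x_0\in\Lambda$. Then $w+Cr$ is a nonnegative Pucci supersolution in $B_r(x_0)$, equal to $Cr$ at $x_0$, and $w^+$ is a Pucci subsolution. The weak Harnack inequality and the local maximum principle give $|w|\le Cr$ in $B_{r/4}(x_0)$. Hence $|w|\le C\dist(\cdot,\Lambda)$ locally, and we conclude by applying the first case in balls that do not meet $\Lambda$.
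\end{proof}

\begin{lemma}\label{contact}
There is $\eta_0>0$ with the following property. If $u$ is a solution in $B_1$, $b>0$, $[\nabla\varphi]_\beta\le\eta_0b$ and $u\le\varphi-b|x_n|+\eta_0b$ in $B_1$, then $B_{1/2}'\subset\Lambda$.
\end{lemma}

\begin{proof}
Assume $b=1$. Let $x_0\in B_{1/2}'$, let $\ell$ be the tangent plane of $\varphi$ at $x_0$, and set
$$
\Psi:=\ell+5\eta_0\left(|x-x_0|^{1+\beta}-N|x_n|^{1+\beta}\right)-\tfrac12|x_n|.
$$
Since $|x-x_0|^{\beta-1}\le|x_n|^{\beta-1}$, we can fix $N$ so that $\mathcal M^+(D^2\Psi)<0$ for $x_n\neq0$. If $10N\eta_0\le1$, then $\Psi\ge u$ on $\partial B_{1/2}(x_0)$, and $\Psi\ge\varphi$ on $B_1'$.

Suppose that $u-\Psi$ has a positive maximum in $B_{1/2}(x_0)$. It is not attained on $\Lambda$, nor, by (B1), where $x_n\ne0$. At the remaining points $u$ is $C^1$ while $\Psi$ has a concave corner, so it is not attained there either. Thus $u(x_0)\le\Psi(x_0)=\varphi(x_0)$.
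\end{proof}

\begin{lemma}\label{decay}
There are $\eta_1,\alpha\in(0,1)$ and $K\geq1$ with the following property. Let $u$ be a solution in $B_R$ with $0\in\Gamma$, let $\ell$ be the tangent plane of $\varphi$ at $0$, and let $S(r):=\sup_{B_r}|u-\ell|$. If $[\nabla\varphi]_\beta\, r^{1+\beta}\le\eta_1S(r)$ for all $r\in[r_0,R]$, then
\begin{equation}\label{a}
S(s)\le K(s/r)^{1+\alpha}S(r)\qquad\text{for }r_0\le s\le r\le R.
\end{equation}
\end{lemma}

\begin{proof}
By scaling and iteration, it is enough to find $\eta_1,\theta_*>0$ such that $S(1)=1$ and $[\nabla\varphi]_\beta\le\eta_1$ imply $S(\theta)\le\theta/2$ for some $\theta\in[\theta_*,1/2]$. Suppose that $u_j,\varphi_j,\ell_j$ violate this with $\eta_1=\theta_*=1/j$.

By (B2) and Lemma \ref{lip}, a subsequence of $u_j-\ell_j$ converges uniformly in $B_{1/2}$ to an even Lipschitz function $w$. It satisfies $w(0)=0$, $w\ge0$ on $B_{1/2}'$ and $\mathcal M^-(D^2w)\le0$, and also $\mathcal M^+(D^2w)\ge0$ for $x_n\ne0$.

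We now use Krylov's boundary argument. Let $b(r)$ be the least number such that $w\ge-b(r)|x_n|$ in $B_r$. It is nonnegative, since otherwise $x_n^2$ would touch $w$ from below at $0$. So $b(r)$ decreases to some $b\ge0$ as $r\to0$. The function $v_r(x)=w(rx)/r+b(r)|x_n|$ is nonnegative in $B_1$. By the Harnack inequality and Hopf's lemma,
$$
b(r)-b(r/2)\ge c\,v_r(e_n/2).
$$
Hence $v_r(e_n/2)\to0$. The Harnack inequality and the Lipschitz bound give $v_r\to0$ uniformly in $B_{1/2}$, that is, $w=-b|x_n|+o(|x|)$.

If $b=0$, then $\sup_{B_\theta}|w|\le\theta/4$ for some $\theta$, a contradiction for large $j$. If $b>0$, Lemma \ref{contact} applies to $u_j$ in a small fixed ball for large $j$, and then $0\notin\Gamma$.
\end{proof}

As a by-product we recover the $C^1$ regularity of \cite{AM}.

\begin{corollary}\label{C1}
A solution with zero obstacle is $C^1$ up to $\{x_n=0\}$ from each side.
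\end{corollary}

\begin{proof}
By Lemma \ref{decay}, $|u|\le C\dist(\cdot,\Gamma)^{1+\alpha}$ locally. In a ball that misses $\Gamma$, either $u$ or the odd reflection of $u|_{\{x_n>0\}}$ is $p$-harmonic. By (B4), $u$ is $C^1$ there from each side, and $|\nabla u|\le C\dist(\cdot,\Gamma)^\alpha$.
\end{proof}

\section{The model profile}\label{s3}

Let $(\rho,\omega)$ be polar coordinates for $\xi\in\R^2$, and set
$$
\mathcal HG:=G_{\rho\rho}+(p-1)\left(\rho^{-1}G_\rho+\rho^{-2}G_{\omega\omega}\right).
$$
The coefficient matrix of $\mathcal H$ is the adjugate of $A(\xi)$. Thus a function $h(y)$ of two variables, with nonzero gradient and invertible Hessian, is $p$-harmonic exactly when its Legendre transform $G(\xi)=\xi\cdot y-h(y)$, $\xi=\nabla h(y)$, solves $\mathcal HG=0$. Recall that $y=\nabla G(\xi)$.

The function $\rho^k\cos\psi$, with $\psi=\nu\omega+\omega_0$, solves $\mathcal HG=0$ when
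\begin{equation}\label{roots}
k^2+(p-2)k=(p-1)\nu^2 .
\end{equation}
The larger root $k_\nu$ increases with $\nu\geq0$, and $k_1=1$. For $\nu>0$ the other root is negative. In complex notation,
\begin{equation}\label{grad}
\nabla(\rho^k\cos\psi)=\rho^{k-1}e^{i\omega}(k\cos\psi-i\nu\sin\psi).
\end{equation}
Solving \eqref{roots} gives $\tau_p=1/(k_3-1)$.

Take $G_0=\rho^{k_3}\cos3\omega$ in the half-plane $|\omega|\le\pi/2$. For $\xi\ne0$ we have $D^2G_0\,\xi=(k_3-1)\nabla G_0\ne0$, so the equation forces $\det D^2G_0<0$. By \eqref{grad}, the argument of $\nabla G_0$ decreases from $\pi$ to $-\pi$ as $\omega$ runs from $-\pi/2$ to $\pi/2$. Hence $\nabla G_0$ is a diffeomorphism of the open half-plane onto the plane slit along the negative axis. We define $U$ as the Legendre transform of $G_0$:
\begin{equation}\label{U}
U(\nabla G_0(\xi)):=(k_3-1)G_0(\xi),\qquad\text{so that}\quad \nabla U(\nabla G_0(\xi))=\xi.
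\end{equation}

In $\R^n$ we regard $U$ as a function of $y=(x_1,x_n)$, and we write
$$
z=(x_2,\dots,x_{n-1}),\qquad \Sigma=\{x_n=0,\ x_1\le0\},\qquad E=\{y=0\}.
$$
The following properties are read from \eqref{grad} and \eqref{U}.
\begin{itemize}
\item $U$ is even, homogeneous of degree $\lambda$, and $p$-harmonic off $\Sigma$.
\item $U$ is smooth up to $\Sigma\setminus E$ from each side, with $D_y^2U$ invertible and $|\nabla U|$ comparable to $|y|^{\tau_p}$.
\item $U=0$ on $\Sigma$, and $\partial_nU<0$ on the upper side of $\Sigma\setminus E$.
\item $U_1:=\partial_1U>0$ off $\Sigma$. Moreover, $U>0$ for $|\arg y|<\pi/3$ and $U<0$ for $\pi/3<|\arg y|<\pi$.
\end{itemize}
So $U$ is a solution with zero obstacle. It depends continuously on $p$, locally in $C^1$ of the closed half-space and smoothly away from $E$. For a unit vector $e\in\R^{n-1}$ and $t\in\R$ we put
$$
U_{e,t}(x):=U(x'\cdot e-t,x_n).
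$$

\begin{proposition}\label{blowup}
Let $n=2$ or $p=2$. Let $h$ be a solution with zero obstacle such that $h=O(|x|^{1+\alpha})$ at the origin, for some $\alpha>0$. Then there are $M\ge0$, $e$ and $r_i\to0$ such that $r_i^{-\lambda}h(r_ix)\to MU_{e,0}$ uniformly in $B_1$.
\end{proposition}

\begin{proof}
For $p=2$ this is (B6). Let $n=2$, and assume that $h$ does not vanish identically near $0$.

By Corollary \ref{C1} and (B5), $f=h_1-ih_2$ is quasiregular in an upper half-disc and continuous up to the diameter. On the diameter, $h_1=0$ at contact points and $h_2=0$ at the other points, so $f^2$ is real. Extend the Beltrami coefficient of $f$ symmetrically, and let $\chi$ be a corresponding quasiconformal map that fixes $0$ and preserves the upper half-plane. By Schwarz reflection, $f^2\circ\chi^{-1}$ is holomorphic near $0$, with a zero of some order $m\ge1$. After composing $\chi$ with a conformal map, we have $f^2=\pm\chi^m$.

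It follows that $\rho=|\nabla h|$ and a continuous branch $\omega$ of $\arg\nabla h$ are coordinates in a punctured half-neighborhood of $0$. They range over a sector of opening $m\pi/2$, which may have several sheets. The Hessian of $h$ is invertible inside this region. Indeed, at a point where it is singular, the equation gives $D^2h=0$. Then $h$ minus its tangent plane starts with a homogeneous polynomial of degree at least three that solves a constant coefficient elliptic equation, and $\nabla h$ is not locally injective.

Thus the Legendre transform $G$ solves $\mathcal HG=0$ in the sector. It is $C^1$ up to the sides, and $G=o(\rho)$ because $\nabla G=y\to0$. On each of the two half-axes $f^2$ has a constant sign. If $f^2<0$, the half-axis lies in $\Lambda$, and $G=0$ on the corresponding side. If $f^2>0$, then $\xi$ is parallel to $y$, and $G_\omega=0$ on that side.

Separating variables, we write $G$ as a convergent sum of modes $c\rho^{k_\nu}\cos\psi$, with $\psi\in\frac\pi2\mathbb Z$ on both sides. Only frequencies $\nu>1$ occur, since $G=o(\rho)$. Let $\nu$ be the first one present. By \eqref{grad}, along the arc of radius $\rho$ the argument of $y=\nabla G$ changes by $(1-\nu)m\pi/2+o(1)$. But $y$ goes from one half-axis to the other through the upper half-plane. Hence
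$$
\nu=1+2/m,\qquad\text{and } |y|\text{ is comparable to }\rho^{k_\nu-1}.
$$

If $m\ge2$, then $k_\nu<k_3$. So $|\nabla h|=o(|y|^{\tau_p})$, and the statement holds with $M=0$.

If $m=1$, exactly one half-axis lies in $\Lambda$. Up to a reflection it is the negative one. Then $h_1>0$ on the positive half-axis and $h_2<0$ on the negative one, so the sector is $-\pi/2\le\omega\le0$. We get $G=cG_0+o(\rho^{k_3})$ and $y=c\nabla G_0+o(\rho^{k_3-1})$, with $c>0$. Therefore $h=\xi\cdot y-G=cU(y/c)+o(|y|^\lambda)$.
\end{proof}

\section{Improvement of flatness}\label{s4}

The linearization of the $p$-Laplacian at $U$ is
\begin{equation}\label{L}
Lv:=\Div\left(|\nabla U|^{p-2}A(\nabla U)\nabla v\right).
\end{equation}
The delicate point in the next lemma is the edge $E$, where $L$ degenerates and the contact set moves.

\begin{lemma}\label{flat}
There are $\e_0,\theta_0,C_0>0$ such that the following holds for admissible $p$. Let $h$ be a solution in $B_{1/2}$ with zero obstacle, and suppose that
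$$
|h-U_{e,t}|\le\e\ \text{ in }B_{1/2},\qquad 0<\e\le\e_0,\quad |t|\le\e_0.
$$
Then there are $\theta\in[\theta_0,1/16]$, $M$, $e'$ and $t'$ with $|M-1|\le C_0\e$, $|t'|\le|t|+C_0\e$ and
$$
|h-MU_{e',t'}|\le\tfrac14\e\,\theta^\lambda\quad\text{in }B_\theta .
$$
\end{lemma}

\begin{proof}
Otherwise there are $p_j\to p_0$, $\e_j\to0$, $t_j\to0$ and $h_j$ for which the conclusion fails with $\theta_0=1/j$ and $C_0=j$. Let $U^j$ and $\lambda_j$ correspond to $p_j$, and let $U$, $\lambda$, $L$ correspond to $p_0$. After a rotation and a translation by $t_je_1$, the functions
$$
v_j:=(h_j-U^j)/\e_j
$$
satisfy $|v_j|\le1$ in $B_{1/4}$. We pass to subsequences freely.

\smallskip
\emph{Step 1: convergence away from $E$.} Near a point outside $\Sigma$, $h_j$ is $p_j$-harmonic for large $j$, because $U>0$ on $\{x_n=0\}\setminus\Sigma$. Near a point of $\Sigma\setminus E$, Lemma \ref{contact} gives $h_j=0$ on $\{x_n=0\}$, and we reflect $h_j$ and $U^j$ oddly.

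In both cases we have two $p_j$-harmonic functions that converge to the same limit, whose gradient does not vanish. By (B4), $v_j$ solves a linear uniformly elliptic equation whose coefficients converge in a H\"older norm to those of $L$. Hence $v_j\to v$ locally uniformly off $E$, with $Lv=0$ off $\Sigma$ and $v=0$ on $\Sigma\setminus E$.

\smallskip
\emph{Step 2: no concentration on $E$.} Fix a continuous $\zeta\ge0$, compactly supported in $B_{1/4}$, with $\zeta=1$ in $B_{1/8}$. Let $\mu$ be the largest possible value of $\lim\zeta(x_j)|v_j(x_j)|$, over all subsequences and all points with $d_j:=\dist(x_j,E)\to0$. It is attained, by a diagonal argument. We claim that $\mu=0$.

Suppose not. Take an optimal sequence $x_j\to x_\infty$ and put $m=\mu/\zeta(x_\infty)$. Let $\hat x_j$ be the projection of $x_j$ on $E$, and set
$$
r_j:=\max\{d_j,\e_j^{1/\lambda_j}\}\to0,\qquad \tilde h_j(x):=r_j^{-\lambda_j}h_j(\hat x_j+r_jx),\qquad \tilde\e_j:=\e_jr_j^{-\lambda_j}\le1 .
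$$
Then $\tilde v_j:=(\tilde h_j-U^j)/\tilde\e_j=v_j(\hat x_j+r_j\,\cdot)$. By maximality, $|\tilde v_j|\le m+o(1)$ on compact sets. Also $|\tilde v_j(\tilde x_j)|\to m$, where $\tilde x_j=(x_j-\hat x_j)/r_j\to\tilde x$.

Assume first that $\tilde\e_j\to0$. Then $\dist(\tilde x,E)=1$. By Step 1, $\tilde v_j$ converges off $E$ to a solution $\tilde v$ of $L\tilde v=0$ in $\R^n\setminus\Sigma$ that vanishes on $\Sigma\setminus E$. As $|\tilde v|$ attains its maximum $m>0$ at $\tilde x$, this contradicts the strong maximum principle.

Assume next that $\tilde\e_j$ has a positive limit. By Lemma \ref{lip} and (B1), $\tilde h_j$ converges to an entire solution $\tilde h$, and $|\tilde h-U|$ attains a positive maximum $m'$ at $\tilde x$. Off $\Sigma$, $U$ is smooth and $\nabla U\ne0$. So, locally off $\Sigma$, the function $g=\tilde h-U$ satisfies
$$
\mathcal M^-(D^2g)\le C|\nabla g|,\qquad\text{and}\qquad \mathcal M^+(D^2g)\ge-C|\nabla g|\ \text{ where }g>0.
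$$
If $\tilde x\notin\Sigma$, the strong maximum principle gives $\tilde h\equiv U\pm m'$. Neither function is a solution.

Hence $\tilde x\in\Sigma$, and $\tilde h(\tilde x)=m'$ because $\tilde h\ge0$ on $\Sigma$. Then $\tilde h$ is $p_0$-harmonic and $C^1$ near $\tilde x$, where $U+m'$ touches it from above. This is impossible on $\Sigma\setminus E$, where $U$ has a concave corner. If $\tilde x\in E$, it gives $\nabla\tilde h(\tilde x)=0$. But $\tilde h\le m'$ in $\{x_1<0\}$, with strict inequality off $\Sigma$, so Hopf's lemma gives $\nabla\tilde h(\tilde x)\ne0$. The claim follows.

\smallskip
\emph{Step 3: conclusion.} By Steps 1 and 2, $v_j\to v$ uniformly in $B_{1/8}$, and $v$ is continuous and vanishes on $\Sigma$. Lemma \ref{linear} provides $c_0,c_1\in\R$, $c\in\R^{n-2}$ and $\theta\le1/16$ such that
$$
\left|v-(c_0+c\cdot z)U_1-c_1U\right|\le\tfrac18\theta^\lambda\quad\text{in }B_{2\theta}.
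$$
Let $e_j'$ be the unit vector in the direction of $(1,\e_jc)$. The functions $\partial_1U^j$ are equicontinuous, so, uniformly in $B_{1/8}$,
$$
(1+c_1\e_j)\,U^j_{e_j',-c_0\e_j}=U^j+\e_j\left[(c_0+c\cdot z)U_1+c_1U\right]+o(\e_j).
$$
Undoing the translation, we see that $h_j$ satisfies the conclusion for large $j$, a contradiction.
\end{proof}

\section{Small gradient estimates}\label{s5}

We first prove the endpoint growth for functions that solve the zero obstacle problem up to errors which are summable over the scales. This result serves both regimes.

\begin{proposition}\label{almost}
Given $K,\alpha,\sigma>0$, there are $\delta,\eta_2,\e_2,C>0$ such that the following holds for $|p-p_0|\le\delta$. Let $w\in C(\overline{B_1})$, $S(r):=\sup_{B_r}|w|$ and $r_0\in[0,1)$. Assume that \eqref{a} holds with $R=1$, and that for each $r\in[r_0,1]$, $r>0$, there is a solution $h$ in $B_{r/2}$ with zero obstacle such that
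\begin{equation}\label{b}
|w-h|\le\gamma(r)S(r)\ \text{ in }B_{r/2},\qquad \gamma(r):=\eta_2\left(r^\sigma+(r_0/r)^\sigma\right).
\end{equation}
Then $S(r)\le Cr^\lambda S(1)$ for $r\in[r_0,1]$. If moreover $r_0=0$ and $|w-U|\le\e_2$ in $B_1$, then $S(r)\ge r^\lambda/C$ for $r\in(0,1]$.
\end{proposition}

\begin{proof}
Decrease $\e_0$ in Lemma \ref{flat} so that $(1+C_0)\e_0\le\theta_0$ and $C_0\e_0\le1/2$. Say that $w$ is $\e$-flat at scale $s$, with amplitude $M>0$, if
$$
|w-MU_{e,t}|\le\e Ms^\lambda\ \text{ in }B_s,\qquad\text{for some }e\text{ and some }|t|\le s.
$$
For small $\e$, this makes $S(s)$ comparable to $Ms^\lambda$.

\smallskip
\emph{Step 1: centering.} There are $\e_1\le\e_0/2$ and $N$ such that $\e_1$-flatness at a scale $s\ge Nr_0$ forces $|t|\le\e_0s$. To see this, normalize $s=M=1$. By \eqref{a},
$$
\sup_{B_r}|U_{e,t}|\le Cr^{1+\alpha}+\e_1\qquad\text{for }r\ge1/N.
$$
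If $\e_0\le|t|\le1$, the left side is at least $c(\e_0)r$ for small $r$, because either $U_{e,t}(0)>0$ or $\partial_nU_{e,t}(0^+)<0$. We reach a contradiction by choosing $r=1/N$ small, and then $\e_1$ small.

\smallskip
\emph{Step 2: flatness persists.} Suppose that $w$ is $\e_2$-flat at scale $s_0$ with amplitude $M_0$, and put $\bar\e_0=\e_2$. Assume inductively that $w$ is $\bar\e_i$-flat at a scale $s_i\ge Nr_0$ with amplitude $M_i$, where $\bar\e_i\le\e_1$.

By Step 1, Lemma \ref{flat} applies to $h(s_ix)/(M_is_i^\lambda)$, with $h$ given by \eqref{b} for $r=s_i$, and with $\e=\bar\e_i+C\gamma(s_i)\le\e_0$. So $w$ is $\bar\e_{i+1}$-flat at a scale $s_{i+1}\in[\theta_0s_i,s_i/16]$, with an amplitude $M_{i+1}$, where
$$
\bar\e_{i+1}=\tfrac12\bar\e_i+C\gamma(s_i),\qquad |M_{i+1}/M_i-1|\le C\left(\bar\e_i+\gamma(s_i)\right).
$$
The new translation is at most $(1+C_0)\e_0s_i\le s_{i+1}$, as required.

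The scales decrease geometrically within $[r_0,1]$, so $\sum\gamma(s_i)\le C\eta_2$ and $\sum\bar\e_i\le C(\e_2+\eta_2)$. Fix $\e_2$ and $\eta_2$ small. Then the induction continues as long as $s_i\ge Nr_0$, and $M_0/2\le M_i\le2M_0$. Thus $S(r)\le CM_0r^\lambda$ for $r\in[r_0,s_0]$. When $r_0=0$ the reverse inequality holds too, and this proves the last assertion.

\smallskip
\emph{Step 3: an alternative.} After decreasing $\delta$ and $\eta_2$, there is $\theta_1>0$ with the following property. For each $r\in[r_0/\theta_1,1]$ with $S(r)>0$, there is $\theta\in[\theta_1,1/4]$ such that either $S(\theta r)\le\theta^\lambda S(r)$, or $w$ is $\e_2$-flat at scale $\theta r$.

If not, take counterexamples with $\delta=\eta_2=\theta_1=1/j$. By \eqref{b} and Lemma \ref{lip}, a subsequence of $w_j(r_jx)/S_j(r_j)$ converges locally uniformly in $B_{1/2}$ to a solution $h$ with exponent $p_0$ and zero obstacle. By \eqref{a}, $|h|\le K|x|^{1+\alpha}$. Apply Proposition \ref{blowup}. For a suitable fixed $\theta$ and large $j$, the first option holds if $M=0$ and the second holds if $M>0$. This is a contradiction.

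\smallskip
Finally, start at $r=1$ and apply Step 3 repeatedly. While the first option occurs, the bound $S(r)\le r^\lambda S(1)$ propagates along scales whose consecutive ratios are at least $\theta_1$. If the second option occurs, the amplitude is at most $CS(1)$, and Step 2 covers all the remaining scales.
\end{proof}

In Theorems \ref{small} and \ref{large}, $u$ is a solution near $\overline{B_R}$, with $0\in\Gamma$, $\varphi(0)=0$ and $[\nabla\varphi]_\beta\le1$. We set
$$
a:=\nabla\varphi(0),\qquad w:=u-a\cdot x',\qquad S(r):=\sup_{B_r}|w|.
$$
We work on a range of scales where the curvature of the obstacle is negligible:
\begin{equation}\label{range}
r^{1+\beta}\le\eta\,(r/R)^{\beta-1/2}S(r)\qquad\text{for }0<r_0\le r\le R.
\end{equation}
We always take $\eta\le\eta_1$, so that \eqref{a} holds.

\begin{theorem}\label{small}
Let $p$ be admissible. There are $\eta,\kappa,C>0$ such that, if \eqref{range} holds and
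$$
|a|\le\kappa S(r_0)/r_0,
$$
then $S(r_0)\le C(r_0/R)^{1+\tau_p}S(R)$.
\end{theorem}

\begin{proof}
Let $r\in[r_0,R]$. By \eqref{a}, $|a|r\le K\kappa(r_0/r)^\alpha S(r)$. By (B2), there is a solution $h$ in $B_r$ with zero obstacle such that $|u-h|\le|a|r+r^{1+\beta}$. Hence
$$
|w-h|\le\left(2K\kappa(r_0/r)^\alpha+\eta(r/R)^{\beta-1/2}\right)S(r).
$$
For small $\kappa$ and $\eta$, Proposition \ref{almost} applies to $w(Rx)$ with $\sigma=\min\{\alpha,\beta-1/2\}$.
\end{proof}

\section{Scaling adjustment}\label{s6}

Here $n$ and $p$ are again arbitrary. Let $a\in\R^{n-1}\setminus\{0\}$, viewed as a vector of $\R^n$. Following \cite[Section 5]{ATV}, we remove from the energy density the part that depends only on boundary values:
$$
H_a(\xi):=\frac{|a|^{2-p}}p\left(|a+\xi|^p-|a|^p-p|a|^{p-2}a\cdot\xi\right).
$$
If $u$ is a solution with obstacle $a\cdot x'$, then $w=u-a\cdot x'$ locally minimizes $\int H_a(\nabla v)$ among functions that are nonnegative on $\{x_n=0\}$. Moreover,
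\begin{equation}\label{taylor}
|\nabla H_a(\xi)-A(a)\xi|\le C|\xi|^2/|a|\qquad\text{for }|\xi|\le|a|/2.
\end{equation}
Put $T:=A(a)^{1/2}$ and $D_r:=TB_r$. The map $T$ fixes $e_n$ and preserves $\{x_n=0\}$, and $B_{r/c_1}\subset D_r\subset B_{c_1r}$ for some $c_1=c_1(p)\ge1$. We need a rate of convergence to the linear problem.

\begin{lemma}\label{adjust}
Let $u$ be a solution in $D_1$ with obstacle $a\cdot x'$, and suppose that $w=u-a\cdot x'$ satisfies $|w|\le1$. Then there is a solution $h$ in $B_{1/2}$, with exponent $2$ and zero obstacle, such that
$$
|w(Tx)-h(x)|\le C|a|^{-2/(n+2)}\quad\text{in }B_{1/2}.
$$
\end{lemma}

\begin{proof}
We may assume that $|a|$ is large, since otherwise $h=0$ works. By Lemma \ref{lip}, $|\nabla w|\le C$ in $D_{3/4}$. Let $g$ minimize $\int_{D_{3/4}}A(a)\nabla v\cdot\nabla v$ among functions that agree with $w$ on $\partial D_{3/4}$ and are nonnegative on $\{x_n=0\}$. Then $h:=g\circ T$ is a solution with exponent $2$, and $|h|\le1$. The variational inequalities for $w$ and $g$ read
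$$
\int_{D_{3/4}}\nabla H_a(\nabla w)\cdot\nabla(g-w)\ge0,\qquad \int_{D_{3/4}}A(a)\nabla g\cdot\nabla(w-g)\ge0.
$$
Adding them and using \eqref{taylor}, we get $\|\nabla(w-g)\|_{L^2}\le C/|a|$. By Poincar\'e's inequality, $\|w-g\|_{L^2}\le C/|a|$. Both functions are uniformly Lipschitz in $D_{5/8}$, so the estimate follows by interpolation.
\end{proof}

\section{Large gradient estimates}\label{s7}

\begin{theorem}\label{large}
Let $n\ge2$ and $1<p<\infty$. There is $\eta>0$ such that, if \eqref{range} holds and
$$
|a|\ge\kappa S(R)/R
$$
for some $\kappa>0$, then $S(r_0)\le C(\kappa)(r_0/R)^{3/2}S(R)$.
\end{theorem}

\begin{proof}
Let $\tilde S(r):=\sup_{D_r}|w|$, and consider the scales $r\in[c_1r_0,cR]$, where $c\le1/c_1$ will depend on $\kappa$. If $c_1r_0\ge cR$, the estimate is trivial. As $S(r/c_1)\le\tilde S(r)\le S(c_1r)$, the function $\tilde S$ satisfies \eqref{a} on this range, with a larger $K$. Moreover, by \eqref{a} and \eqref{range},
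$$
\frac{\tilde S(r)}{|a|r}\le\frac C\kappa\left(\frac rR\right)^\alpha,\qquad \sup_{D_r}|\varphi-a\cdot x'|\le C\eta\left(\frac rR\right)^{\beta-1/2}\tilde S(r).
$$

Use (B2) to replace the obstacle by $a\cdot x'$ in $D_r$. Then dilate by $r$ and divide by $2\tilde S(r)$. The slope of the obstacle becomes $ar/(2\tilde S(r))$, while $T$ is unchanged. Lemma \ref{adjust} gives a solution $h$ in $B_{r/2}$, with exponent $2$ and zero obstacle, such that
$$
|w\circ T-h|\le C\left[\eta\left(\frac rR\right)^{\beta-1/2}+\left(\frac1\kappa\left(\frac rR\right)^\alpha\right)^{\frac2{n+2}}\right]\tilde S(r).
$$
Take $\sigma=\min\{\beta-1/2,\,2\alpha/(n+2)\}$. Choose $\eta$ small, independently of $\kappa$, and then $c$ small. The function $w(cR\,Tx)$ now satisfies the assumptions of Proposition \ref{almost} with exponent $2$. Therefore
$$
S(r_0)\le\tilde S(c_1r_0)\le C\left(\frac{c_1r_0}{cR}\right)^{3/2}S(R).\qedhere
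$$
\end{proof}

Combining the two regimes, we arrive at the main result.

\begin{theorem}\label{main}
Let $u$ be a solution of \eqref{EL} with $\varphi\in C^{1,\beta}(B_1')$, $1/2<\beta\le1$, and let $\tau_p$, $\tau$ be given by \eqref{tau}.
\begin{enumerate}
\item[(i)] If $n=2$ and $1<p<\infty$, or if $n\ge3$ and $|p-2|\le\delta(n,\beta)$, then
$$
\|u\|_{C^{1,\tau}(\overline{B_{1/2}^+})}\le C\left(\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^{1,\beta}(B_1')}\right),
$$
with $C=C(n,p,\beta)$. If in addition $\varphi=0$ and $x_0\in\Gamma\cap B_{1/2}$, then $|u(x)|\le C\|u\|_{L^\infty(B_1)}|x-x_0|^{1+\tau_p}$.
\item[(ii)] For all $n$ and $p$, if $x_0\in\Gamma$ and $\nabla\varphi(x_0)\ne0$, then
$$
u(x)=\varphi(x_0)+\nabla\varphi(x_0)\cdot(x'-x_0)+O(|x-x_0|^{3/2}).
$$
\item[(iii)] For all $n$ and $p$, there is a solution with a linear obstacle that is not in $C^{1,\tau'}(\overline{B_{1/2}^+})$ for any $\tau'>\tau$.
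\end{enumerate}
\end{theorem}

\begin{proof}
Normalize $\|u\|_{L^\infty}+\|\varphi\|_{C^{1,\beta}}\le1$.

\smallskip
\emph{Proof of (i) at the free boundary.} Let $x_0\in\Gamma\cap B_{3/4}$. Translate $x_0$ to the origin, subtract $\varphi(x_0)$, and define $a$ and $S$ as in Section \ref{s5}. We claim that
\begin{equation}\label{growth}
S(r_0)\le Cr_0^{1+\tau}\qquad\text{for }0<r_0\le1/8.
\end{equation}
Let $\eta$ be valid for both Theorems \ref{small} and \ref{large}, and let $\kappa$ be as in Theorem \ref{small}. Fix a universal $Q\ge1/\eta$ with $S(1/8)\le Q\,8^{-1-\tau}$. We may assume that $S(r_0)>Qr_0^{1+\tau}$. Let $R\in(r_0,1/8]$ be the first radius with $S(R)=QR^{1+\tau}$. Then $S(r)\ge Qr^{1+\tau}$ on $[r_0,R]$, and \eqref{range} follows because $\tau\le1/2$.

Let $r_1$ be the smallest radius in $[r_0,R]$ with $|a|\le\kappa S(r_1)/r_1$, and put $r_1=R$ if there is none. We have
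$$
S(r_1)\le CQr_1^{1+\tau}.
$$
This is clear if $r_1=R$, and otherwise it follows from Theorem \ref{small} on $[r_1,R]$. If $r_1>r_0$, then $|a|\ge\kappa S(r_1)/r_1$, and Theorem \ref{large} on $[r_0,r_1]$ gives
$$
S(r_0)\le C(r_0/r_1)^{3/2}S(r_1)\le Cr_0^{1+\tau}.
$$
This proves \eqref{growth}. When $\varphi=0$, Lemma \ref{decay} and Proposition \ref{almost} apply directly to $u$, with $r_0=0$ and $h=u$, and give the rate $1+\tau_p$.

\smallskip
\emph{Proof of (i) in the half-ball.} Let $x\in\overline{B_{1/2}^+}\setminus\Gamma$ and $d=\min\{\dist(x,\Gamma),1/16\}$. If $d<1/16$, let $\ell_x$ be the tangent plane of $\varphi$ at a nearest point of $\Gamma$. Otherwise let $\ell_x=0$. By \eqref{growth}, $|u-\ell_x|\le Cd^{1+\tau}$ in $B_d(x)$.

The set $B_d(x)\cap\{x_n=0\}$ is either contained in $\Lambda$ or disjoint from it. So Lemma \ref{away}, rescaled, gives
$$
|\nabla u(x)-\nabla\ell_x|\le Cd^\tau,\qquad [\nabla u]_{C^{\tau}(B_{d/16}(x)\cap\{x_n\ge0\})}\le C.
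$$
The second bound controls $|\nabla u(x)-\nabla u(\tilde x)|$ when one of the two points lies in the small ball around the other. For the remaining pairs we use the first bound and the H\"older continuity of $\nabla\varphi$.

\smallskip
\emph{Proof of (ii).} Localize near $x_0$, and define $R$ as above with $1/2$ in place of $\tau$. Then $S(R)/R\le Q$, and Theorem \ref{large} applies on $[r_0,R]$ with $\kappa=|a|/Q$.

\smallskip
\emph{Proof of (iii).} For $p\ge2$, take $u=U$. Let $p<2$ and $a=Ne_1$. Let $V$ be the profile \eqref{U} with exponent $2$, and set $g=V\circ T^{-1}$. Let $w_N+a\cdot x'$ be the solution in $D_1$ with obstacle $a\cdot x'$ and boundary values $g+a\cdot x'$.

By comparison and Lemma \ref{lip}, the functions $w_N$ are bounded and locally uniformly Lipschitz. We have $\int H_a(\nabla w_N)\le\int H_a(\nabla g)$. Also $H_a(\xi)\ge c|\xi|^p-C$ for $N\ge1$, and $0\le H_a(\xi)\to\frac12A(e_1)\xi\cdot\xi$ locally uniformly as $N\to\infty$. Hence any limit of $w_N$ has the boundary values of $g$, satisfies the constraint, and has quadratic energy at most that of $g$. As $g$ is the unique minimizer, $w_N\to g$ locally uniformly.

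By Lemma \ref{contact} there are free boundary points $x_N\to0$, and
$$
2^{3/2}w_N(x_N+Tx/2)\to V\quad\text{uniformly in }B_1.
$$
As in the proof of Theorem \ref{large}, for large $N$ these functions satisfy the assumptions of Proposition \ref{almost} with exponent $2$ and $r_0=0$. So $\sup_{B_r(x_N)}|w_N|\ge cr^{3/2}$ for small $r$, while $w_N=o(|x-x_N|)$ by Lemma \ref{decay}. A dilation gives the required solution in $B_1$.
\end{proof}

\appendix
\section{}\label{AppA}

We prove here the expansion for the linearized problem and the estimate away from the free boundary.

\begin{lemma}\label{linear}
Let $n=2$ or $\tau_p<1$. Let $v$ be even and continuous near the origin, with $v=0$ on $\Sigma$ and $Lv=0$ off $\Sigma$. Then there are $c_0,c_1\in\R$ and $c\in\R^{n-2}$ such that
$$
v=(c_0+c\cdot z)U_1+c_1U+o(|x|^\lambda).
$$
\end{lemma}

\begin{proof}
Write $L=L_y+|\nabla U|^{p-2}\Delta_z$, and note that $L$ annihilates both components of $\nabla_yU$.

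\smallskip
\emph{Step 1: regularity in $z$, for $n\ge3$.} Since $|\nabla U_1|\ge c|y|^{\tau_p-1}$ and $U_1\le C|y|^{\tau_p}$, we have
$$
L\big(U_1^{1/2}\big)\le-c|\nabla U|^{p-2}|y|^{\tau_p/2-2}.
$$
Consider a small cylinder $\{|y|<s,\ |z-z_0|<s\}$ with $\Sigma$ removed. For large $N$, the function $NU_1^{1/2}+|z-z_0|^2/s^2$ is a supersolution there. It dominates $|v|/\|v\|_\infty$ on the boundary, because boundary Schauder estimates give $|v|\le C\|v\|_\infty U_1$ on $\{|y|=s\}$. Taking $z=z_0$, we find $|v|\le C\|v\|_\infty|y|^{\tau_p/2}$. With scaled Schauder estimates, this yields a local H\"older estimate for $v$.

The problem is linear and invariant under translations in $z$. Iterating the H\"older estimate on incremental quotients \cite[Lemma 5.6]{CC}, we see that all the $z$-derivatives of $v$ are continuous and solve the same problem.

\smallskip
\emph{Step 2: the planar expansion.} Let $g(y)$ be one of the functions $v(y,0)$, $\partial_{z_i}v(y,0)$. Then $L_yg=|\nabla U|^{p-2}f$ with $f$ bounded, and $f=0$ if $n=2$. Write $g(y)=G(\nabla U(y))$ and $P=D_y^2U$, and let $A$ denote the planar matrix $A(\nabla U)$. As $AP$ is trace-free, the Cayley--Hamilton theorem gives $PAP=|\det P|\operatorname{adj}A$. By the chain rule,
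$$
L_yg=|\nabla U|^{p-2}\tr(PAP\,D^2G)=|\nabla U|^{p-2}|\det P|\,\mathcal HG.
$$
In the variable $t=\log\rho$ this becomes
$$
G_{tt}+(p-2)G_t+(p-1)G_{\omega\omega}=F,\qquad |\omega|<\pi/2,\quad t<t_0.
$$
Here $G$ is bounded, even in $\omega$, and zero for $|\omega|=\pi/2$. Moreover $|F|\le C|y|^2\le Ce^{2(k_3-1)t}$. If $\tau_p<1$, then $2(k_3-1)>k_3$, and if $n=2$, then $F=0$. In either case $|F|\le Ce^{kt}$ for some $k\in(k_3,k_5)$.

Expand $G=\sum_{\nu\text{ odd}}G_\nu(t)\cos\nu\omega$. Each $G_\nu$ is a bounded solution of an ordinary differential equation with characteristic roots given by \eqref{roots}. Thus $G_\nu=b_\nu e^{k_\nu t}+O(e^{kt})$ for $\nu=1,3$. For $\nu\ge5$, the maximum principle gives
$$
|G_\nu|\le C\left(\nu^{-2}e^{kt}+e^{k_\nu(t-t_0)}\right).
$$
Summing, we get $G=b_1\rho\cos\omega+b_3G_0+O(\rho^k)$. By \eqref{U}, this means that $g=b_1U_1+b_3\tau_pU+o(|y|^\lambda)$.

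If $n=2$, we are done. Otherwise we insert these expansions into
$$
v(y,z)=v(y,0)+z\cdot\nabla_zv(y,0)+O(|z|^2)
$$
and use $\lambda<2$.
\end{proof}

\begin{lemma}\label{away}
Let $p$ be admissible. Let $u$ be $p$-harmonic in $B_1^+$, continuous up to $B_1'$, and equal to $\varphi$ there. Then, for every affine $\ell$,
$$
\|\nabla(u-\ell)\|_{C^{\tau}(\overline{B_{1/2}^+})}\le C\left(\|u-\ell\|_{L^\infty(B_1^+)}+[\nabla\varphi]_\beta\right).
$$
If $u$ is $p$-harmonic in $B_1$, the same holds in full balls, without the last term.
\end{lemma}

\begin{proof}
We treat both cases together. By iteration and Campanato's characterization, and since $\beta>\tau$, it suffices to find $\eta,\theta_*>0$ with the following property. If $|u-\ell|\le1$ and $[\nabla\varphi]_\beta\le\eta$, then $|u-\ell'|\le\theta^{1+\tau}$ in the ball (or half-ball) of radius $\theta$, for some affine $\ell'$ and some $\theta\in[\theta_*,1/2]$.

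Take counterexamples with $\eta=\theta_*=1/j$ and $p_j\to p_0$. By (B1) and (B3), a subsequence of $u_j-\ell_j$ converges locally uniformly to a function $w$, which is affine on $B_1'$ in the boundary case. We obtain a contradiction once we know that $w$ differs from an affine function by $o(|x|^{1+\tau})$, with $\tau$ corresponding to $p_0$.

If $|\nabla\ell_j|\to\infty$, then $\tr(A(e)D^2w)=0$ for a unit vector $e$, and $w$ is smooth. Otherwise $w$ differs by an affine function from a $p_0$-harmonic function $u_\infty$. If $p_0=2$ or $\nabla u_\infty(0)\ne0$, then $u_\infty$ is smooth near $0$ by (B4). In the remaining case $n=2$ and the boundary values, if any, are constant. After an odd reflection, (B5) applies, and its exponent $k_2/(k_2-1)$ is larger than $k_3/(k_3-1)\ge1+\tau$.
\end{proof}

\section{}\label{AppB}

The following known facts are used in the text. We denote by $\mathcal M^\pm$ the Pucci operators with ellipticity constants $\min\{1,p-1\}$ and $\max\{1,p-1\}$.

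\smallskip
\noindent\textbf{(B1)} \cite{JLM}. A continuous function is $p$-superharmonic if and only if it is a viscosity supersolution of $\tr(A(\nabla u)D^2u)=0$. In particular, if $u$ is a solution and $\ell$ is affine, then $\mathcal M^-(D^2(u-\ell))\le0$ everywhere and $\mathcal M^+(D^2(u-\ell))\ge0$ off $\Lambda$. Locally uniform limits of solutions, with converging obstacles and exponents, are solutions.

\smallskip
\noindent\textbf{(B2)} \cite{HKM,MZ}. In a ball or ellipsoid, the minimization problem with a H\"older continuous thin obstacle and compatible boundary values has a unique minimizer. It is continuous, is characterized by \eqref{EL}, and increases with the data. Consequently, if $u$ is a solution with obstacle $\varphi$ and $|\varphi-\tilde\varphi|\le\e$, then the solution $\tilde u$ with obstacle $\tilde\varphi$ and boundary values $u+\e$ satisfies $|u-\tilde u|\le\e$.

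\smallskip
\noindent\textbf{(B3)} \cite{CC}. Pucci supersolutions satisfy the weak Harnack inequality, the strong minimum principle and Hopf's lemma. Subsolutions satisfy the local maximum principle. Functions satisfying both inequalities obey the Harnack inequality, and H\"older estimates up to a flat boundary with H\"older data.

\smallskip
\noindent\textbf{(B4)} \cite{L,T}. For $p$-harmonic functions there are local $C^{1,\alpha}$ estimates in terms of the supremum norm, locally uniform in $p$. They hold up to a flat boundary with affine data. Such functions are smooth where the gradient does not vanish, and analytic at interior points of that set. A $p$-harmonic function that vanishes on a flat boundary has a $p$-harmonic odd reflection.

\smallskip
\noindent\textbf{(B5)} \cite{IM}. In the plane, the complex gradient of a $p$-harmonic function is quasiregular. At a critical point $y_0$ one has $u-u(y_0)=O(|y-y_0|^{\mu})$, where
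$$
\mu=\frac{k_2}{k_2-1}=1+\frac{p+\sqrt{p^2+12(p-1)}}{6(p-1)}.
$$

\smallskip
\noindent\textbf{(B6)} \cite{AC,ACS}, \cite[Chapter 9]{PSU}. Let $p=2$, and let $h$ be a solution with zero obstacle such that $h=O(|x|^{1+\alpha})$. Then $r^{-n-2}\int_{\partial B_r}h^2$ is nondecreasing, and $h=O(|x|^{3/2})$. Every subsequential limit of $r^{-3/2}h(rx)$ as $r\to0$ is a nonnegative multiple of $\operatorname{Re}(x'\cdot e+i|x_n|)^{3/2}$, for some unit vector $e$.

\end{document}
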